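\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{teoIntro}{Theorem}
\newtheorem{coroIntro}[teoIntro]{Corollary}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{remark}[teo]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Xx}{\mathfrak{X}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
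\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hc}{hc}

\title[$\g$-skein algebras of closed surfaces]{The $\g$-skein algebras of closed surfaces are domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be a complex semisimple Lie algebra. We show that the $\g$-skein algebra of every closed oriented surface is a domain, over any field of characteristic zero and for any quantum parameter which is not a root of unity. This answers a question of Baseilhac, Faitg and Roche. For the torus we identify the skein algebra with the Weyl group invariants of a quantum torus, which proves the simply connected semisimple case of an isomorphism conjectured by Gunningham, Jordan and Vazirani.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
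Let $\g$ be a complex semisimple Lie algebra, $G$ the associated simply connected group, $W$ the Weyl group, and $Q\subset P$ the root and weight lattices. Let $D$ be the least positive integer with $DP\subset Q$. Throughout the paper
\[
\text{$k$ is a field of characteristic $0$,\quad $t\in k^\times$ is not a root of unity,\quad $q=t^D$.}
\]
The finite-dimensional $U_q(\g)$-modules of type $1$ over $k$ form a semisimple ribbon category $\mathcal C$. The skein algebra $\Ss_\g(\Sigma)$ of a connected oriented surface $\Sigma$ is spanned by the $\mathcal C$-colored ribbon graphs in $\Sigma\times[0,1]$, modulo the local relations given by the Reshetikhin--Turaev functor. We write $\Sigma_{g,n}$ for the surface of genus $g$ with $n$ punctures, and $\Sigma_g=\Sigma_{g,0}$.

Baseilhac, Faitg and Roche \cite{BFR1} proved, for $k=\mathbb C(q^{1/D})$, that $\Ss_\g(\Sigma_{g,n})$ is Noetherian and finitely generated, and that it is a domain if $n\geq1$. They left open whether $\Ss_\g(\Sigma_g)$ is a domain. In the punctured case the skein algebra is a subalgebra of a graph algebra. In the closed case it is a quotient of such a subalgebra, and zero divisors could appear in the quotient.

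As far as we know, the question had been settled in two cases. Przytycki and Sikora \cite{PS} treated $\g=\mathfrak{sl}_2$ in every genus. Gunningham, Jordan and Vazirani \cite{GJV} treated the torus in type $A$: by means of double affine Hecke algebras they identified its skein algebra with the $W$-invariants of a quantum torus, extending a theorem of Frohman and Gelca \cite{FG}. They conjectured the same description in all types. In genus $g\geq2$, already for $\mathfrak{sl}_3$, the domain property is listed as a problem for future work in \cite{SW}. At roots of unity, graph algebras and their invariant subalgebras are shown to be domains in \cite{BFR2}, which deals with surfaces with boundary, and the reduction to closed surfaces is studied in \cite{GaJS} from the point of view of Azumaya loci.

\subsection{Summary of results}
Our first result answers the question, with no genericity assumption on $t$.

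\begin{teoIntro}[Theorems \ref{thmHigher} and \ref{thmTorus}]\label{thmA}
For every $\g$ and every $g\geq0$, the algebra $\Ss_\g(\Sigma_g)$ is a domain.
\end{teoIntro}

For the sphere the algebra is $k$. For the torus we prove more. Let $\T$ be the $k$-algebra with basis $\sY^\xi\sX^\nu$ ($\xi,\nu\in P$) and relations
\[
\sX^\nu\sX^{\nu'}=\sX^{\nu+\nu'},\qquad \sY^\xi\sY^{\xi'}=\sY^{\xi+\xi'},\qquad \sX^\nu\sY^\xi=q^{2(\nu,\xi)}\sY^\xi\sX^\nu .
\]
It is a domain, on which $W$ acts diagonally. Let $\ch_V$ be the character of $V\in\mathcal C$.

\begin{teoIntro}[Theorem \ref{thmTorus}]\label{thmB}
There is an isomorphism of algebras $\Ss_\g(\Sigma_1)\to\T^W$ which sends the two standard loops colored by $V$ to $\ch_V(\sX)$ and $\ch_V(\sY)$. These loops generate $\Ss_\g(\Sigma_1)$, which is a simple algebra.
\end{teoIntro}

This is a quantum version of the Levasseur--Stafford theorem \cite{LS1,LS2}. Its classical limit, which we do not use, is due to Li, Nadler and Yun \cite{LNY}. Combining Theorem \ref{thmA} with \cite{BFR1} we obtain:

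\begin{coroIntro}
Over $\mathbb C(q^{1/D})$, the algebra $\Ss_\g(\Sigma_{g,n})$ is a finitely generated Noetherian domain for all $\g$, $g$ and $n$.
\end{coroIntro}

Let us describe the proofs. For $g\geq2$ the skein algebra acts faithfully by endomorphisms on a cyclic module $\Mm$ over the graph algebra. We specialize to a finite field in which $t$ has large prime order $\ell$. There $\Mm$ becomes a torsion-free sheaf of rank $\ell^\delta$ on the representation variety of $\pi_1(\Sigma_g)$, where $\delta$ is the dimension of this variety. The integrality of Hilbert series forces every non-zero submodule to have rank at least $\ell^\delta$. Hence non-zero endomorphisms are injective. The central Frobenius subalgebra used here is that of \cite{GaJS,BFR2}, which we need in mixed characteristic. Comparisons of Hilbert functions through the Frobenius map are familiar for holonomic $\mathcal D$-modules \cite{Ko,Bi}.

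For $g=1$ the classical moment map is not flat, and we argue differently. The skein algebra is the cocenter of the skein category of the annulus, which acts on Verma modules by the projective functors of Bernstein and Gelfand \cite{BG}. Traces give a morphism to $\T^W$. We prove that it is injective by bounding the fibers of the cocenter over the center of $U_q(\g)$; a filtration of the same kind is used in \cite{EL} for the cocenter of the Hecke category. Surjectivity follows by an argument of \cite{LS1}.

We do not treat integral forms of skein algebras or their specializations at arbitrary roots of unity. Remark \ref{remRoots} records what the method gives in that direction.

\section{Preliminaries}

\subsection{Quantum groups and integral forms}\label{secInt}
We follow the conventions of \cite{BFR1}. Thus $U$ is the simply connected quantum group over $k$, generated by $E_i$, $F_i$ and $K_\nu$ ($\nu\in P$), with $K_i=K_{\alpha_i}$ and
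\[
\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes1+K_i^{-1}\otimes F_i .
\]
We denote by $V_\lambda$ the simple module of highest weight $\lambda\in P_+$, and by $V[\nu]$ the weight spaces of a module $V$. We write $\nu\leq\nu'$ if $\nu'-\nu\in Q_+$, and we put $\hgt(\nu)=\langle\nu,2\rho^\vee\rangle\in\Z$ and $d=\dim G$.

Let $\A=\Z[t^{\pm1}]$ be the ring of Laurent polynomials. A subscript $B$ denotes base change to a commutative $\A$-algebra $B$, for instance $k$. The $R$-matrix is
\begin{equation}\label{eqR}
R=\Theta\prod_{\beta>0}\ \sum_{n\geq0}u_{\beta,n}\,(q_\beta-q_\beta^{-1})^n\,[n]_{q_\beta}!\;E_\beta^{(n)}\otimes F_\beta^{(n)},
\end{equation}
where $u_{\beta,n}\in\A^\times$, $u_{\beta,0}=1$, and $\Theta$ acts on vectors of weights $\nu,\nu'$ by $q^{(\nu,\nu')}\in\A^\times$.

Let $(\Oo,\star)$ be Lusztig's integral form over $\A$ of the quantized coordinate algebra. Lusztig's integral quantum group acts on it by the coregular actions $\rhd$ and $\lhd$; ``subbimodule'' refers to these actions. We use the following facts, for which see \cite{Ka}, \cite[Chap.~27, 29]{Lu2} and \cite{Lu3}.
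\begin{itemize}
\item[(O1)] $\Oo$ is a Hopf algebra, free over $\A$ on the dual canonical basis. Its specialization at $t=1$ is the coordinate ring $\Z[G]$ of the Chevalley group scheme.
\item[(O2)] The elements of $\Oo$ which are combinations of matrix coefficients of the $V_{\lambda'}$, $\lambda'\leq\lambda$, form a subbimodule $\Oo_{\leq\lambda}$ spanned by a finite part of this basis. The quotient $\Rr_\lambda=\Oo_{\leq\lambda}/\Oo_{<\lambda}$ is the exterior tensor product of the dual Weyl modules of highest weights $\lambda$ and $-w_0\lambda$. In particular, over any field its endomorphisms are scalars, and each of its non-zero subbimodules contains the class $c_\lambda$ of the highest matrix coefficient.
\item[(O3)] The product induces surjections $\Rr_\lambda\otimes\Rr_{\lambda'}\to\Rr_{\lambda+\lambda'}$, and $c_\lambda\star c_{\lambda'}=c_{\lambda+\lambda'}$.
\end{itemize}
We filter $\Oo$ by $\Oo^{\leq m}=\sum_{\hgt\lambda\leq m}\Oo_{\leq\lambda}$, so that $\gr\Oo=\Rr:=\bigoplus_\lambda\Rr_\lambda$. Tensor powers of $\Oo$ and of $\Z[G]$ carry the tensor product filtration.

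\subsection{Graph algebras and quantum reduction}\label{secGraph}
Let $r_j^+\otimes r_j^-$, $j=1,\dots,4$, be copies of $R$, with summation understood. The loop algebra $\Ee=\Ll_{0,1}$ is the module $\Oo$ with a product given by either of the formulas
\begin{align}
\varphi\psi&=\bigl(r_2^-S(r_1^-)\rhd\varphi\bigr)\star\bigl(r_2^+\rhd\psi\lhd r_1^+\bigr),\label{eq1}\\
\psi\varphi&=\bigl(\varphi\lhd r_1^+r_2^+\bigr)\star\bigl(S(r_1^-)\rhd\psi\lhd r_2^-\bigr).\label{eq2}
\end{align}
The counit $\varepsilon$ is a character of $\Ee$. The graph algebra $\Ll=\Ll_{g,0}$ is the module $\Oo^{\otimes2g}$, regarded as the ordered product of the images of algebra embeddings $\ii_{B(1)},\ii_{A(1)},\dots,\ii_{B(g)},\ii_{A(g)}\colon\Ee\to\Ll$. They satisfy
\begin{align}
\ii_{A(i)}(\varphi)\,\ii_{B(i)}(\psi)&=\ii_{B(i)}\bigl(r_4^-r_3^+\rhd\psi\lhd r_1^+r_2^+\bigr)\,\ii_{A(i)}\bigl(r_3^-S(r_1^-)\rhd\varphi\lhd r_2^-r_4^+\bigr),\label{eq3}\\
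\ii_{Y(j)}(\varphi)\,\ii_{X(i)}(\psi)&=\ii_{X(i)}\bigl(S(r_3^+r_4^+)\rhd\psi\lhd r_1^+r_2^+\bigr)\,\ii_{Y(j)}\bigl(S(r_1^-r_3^-)\rhd\varphi\lhd r_2^-r_4^-\bigr),\label{eq4}
\end{align}
for $i<j$ and $X,Y\in\{A,B\}$; see \cite[\S3.1, \S3.5, \S4.1]{BFR1}. By \eqref{eqR} these formulas make sense over $\A$, and they respect the filtrations.

The quantum moment map is the algebra morphism $\mu\colon\Ee\to\Ll$ of \cite[\S7.2]{BFR1}. In terms of the convolution $*$ of linear maps on the coalgebra $\Oo$, it reads
\begin{equation}\label{eqmu}
\mu=v^{2g}*\mu_1*\dots*\mu_g,\qquad \mu_i=\ii_{B(i)}*\ii_{A(i)}^{-1}*\ii_{B(i)}^{-1}*\ii_{A(i)} .
\end{equation}
Here $v$ is the ribbon element, viewed as a linear form on $\Oo$, and the inverses are convolution inverses. Both $v^2$ and these inverses are expressed by means of $R$ and the antipodes \cite[\S2.1, \S3.4]{BFR1}, so $\mu$ is defined over $\A$. At $t=1$ we have $\Ll=\Z[G^{2g}]$, and $\mu$ is the pull-back by
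\[
\mu_{\rm cl}\colon G^{2g}\to G,\qquad (b_1,a_1,\dots,b_g,a_g)\mapsto\textstyle\prod_i b_ia_i^{-1}b_i^{-1}a_i .
\]
Put $I=\Ll\,\mu(\ker\varepsilon)$ and
\[
\Mm=\Ll/I=\Ll\otimes_\Ee\A .
\]
The subalgebra $\Ll_k^U$ of invariant elements satisfies $I_k\Ll_k^U\subset I_k$, and
\begin{equation}\label{eqSkein}
\Ss_\g(\Sigma_g)\cong\Ll_k^U/(\Ll_k^U\cap I_k).
\end{equation}
This is proved in \cite[\S7]{BFR1}; the description by quantum reduction holds for any semisimple ribbon category \cite{BBJ2,Co,GJS}. Hence right multiplication embeds $\Ss_\g(\Sigma_g)^{\rm op}$ in $\End_{\Ll_k}(\Mm_k)$.

\subsection{The loop algebra inside $U$}\label{secPhi}
The map $\Phi\colon\Ee_k\to U$, $\varphi\mapsto\varphi(r_1^+r_2^-)\,r_1^-r_2^+$, is an algebra morphism. It preserves counits, intertwines the coadjoint and adjoint actions, and its image is a right coideal \cite[\S3.3, \S7.2]{BFR1}. We recall its standard properties, in a form which is visibly valid for our $t$. Write $R=\Theta\sum_{\mathbf a}z_{\mathbf a}E^{\mathbf a}\otimes F^{\mathbf a}$ in PBW bases, where all $z_{\mathbf a}$ are non-zero. If $\beta_{\mathbf a}$ is the weight of $E^{\mathbf a}$ and $1_\xi$ is the projector onto the weight $\xi$, then
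\begin{equation}\label{eqPhi}
\Phi(\varphi)=\sum_{\mathbf a,\mathbf b,\xi}z_{\mathbf a}z_{\mathbf b}\;\varphi(E^{\mathbf a}1_\xi F^{\mathbf b})\;K_{\xi+\beta_{\mathbf a}}F^{\mathbf a}K_\xi E^{\mathbf b}.
\end{equation}
By the PBW theorem, $\Phi$ is injective and takes values in the subalgebra $U'$ generated by the $E_i$, $F_iK_i$ and $K_{2\xi}$. The lowest matrix coefficients are sent to the elements $K_{-2\lambda}$, $\lambda\in P_+$, which form an Ore set in $\Phi(\Ee_k)$. Applying the adjoint action to $K_{-2\varpi_i}$ shows that the image contains $E_iK_{-2\varpi_i}$ and $F_iK_iK_{-2\varpi_i}$. So the localization of $\Phi(\Ee_k)$ is $U'$. Moreover $U$ is free over $U'$ on representatives $K_\xi$ of $P/2P$. Thus $U$ is flat over $\Ee_k$.

\subsection{The representation scheme}\label{secX}
Let $g\geq2$, $\delta=(2g-1)d$, and let $\Xx=\mu_{\rm cl}^{-1}(1)$, a scheme over $\Z$. Since $G$ is simply connected, $\Xx_{\mathbb C}$ is irreducible by a theorem of J.~Li \cite{Li}. The map $\mu_{\rm cl}$ is smooth at the representations with finite centralizer \cite{Go}. Such representations exist: take all $a_i=1$, and $b_1,b_2$ generating a Zariski dense subgroup. So $\Xx_{\mathbb C}$ has dimension $\delta$ and is a generically reduced local complete intersection. It is therefore integral.

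Give $\Z[\Xx]$ the quotient filtration. By (O3) its graded ring is finitely generated. By generic freeness and spreading out, there is an integer $N_0\geq1$ such that $\gr\Z[\Xx]$ is free over $\Z[1/N_0]$ and the fibers of $\Xx$ over $\Z[1/N_0]$ are geometrically integral of dimension $\delta$. For a field $\kappa$ in which $N_0$ is invertible, the function $\dim\kappa[\Xx]^{\leq m}$ does not depend on $\kappa$. It is a non-decreasing quasi-polynomial of degree $\delta$ for large $m$. Hence there is a rational number $e>0$, independent of $\kappa$, such that
\begin{equation}\label{eqe}
\dim\kappa[\Xx]^{\leq m}\sim e\,m^\delta/\delta!\qquad(m\to\infty).
\end{equation}

\section{Filtrations of the graph algebra}

We need an integral and quantitative form of the Noetherianity theorem of \cite{BFR1}. The triangular commutation relations below are of the type used there and in \cite[\S I.8]{BrG}.

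\begin{prop}\label{propPBW}
There are elements $x_1,\dots,x_s\in\Ll$, integers $n_i\geq1$, and a total order $\prec$ on $\N^s$, compatible with addition and refining the degree $|a|=\sum n_ia_i$, with the following properties, where $x^a=x_1^{a_1}\cdots x_s^{a_s}$.

\noindent 1. $\Ll^{\leq m}$ is spanned over $\A$ by the $x^a$ with $|a|\leq m$.

\noindent 2. $x^ax^b\in t^{\Z}\,x^{a+b}+\sum_{c\prec a+b}\A x^c$ for all $a,b$.

\noindent The same holds for $\Ee$.
\end{prop}

\begin{proof}
A weight vector $\varphi$ of $\Rr$ has two \emph{legs}, with weights $\xi_1,\xi_2$ defined by $\varphi\lhd K_\nu=q^{(\nu,\xi_1)}\varphi$ and $K_\nu\rhd\varphi=q^{-(\nu,\xi_2)}\varphi$. In \eqref{eq1}--\eqref{eq4}, each copy of $R$ acts on two legs. The term $\Theta$ contributes a power of $t$. Every other term moves a weight $\gamma\in Q_+\setminus\{0\}$ from the leg acted on by $r^+$ to the leg acted on by $r^-$.

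Write \eqref{eq1} and \eqref{eq2} as $\varphi\psi=\star\,J_1(\varphi\otimes\psi)$ and $\psi\varphi=\star\,J_2(\varphi\otimes\psi)$. The operators $J_1,J_2$ are automorphisms of $\Rr_\lambda\otimes\Rr_{\lambda'}$. By (O3), $\gr\Ll$ is therefore generated by the images, under the $2g$ embeddings $\ii$, of weight bases of the $\Rr_{\varpi_j}$. Let $x_1,\dots,x_s$ be lifts of these generators and $n_i$ their degrees.

Number the first legs of $B(i)$ and $A(i)$ by $4i-3$ and $4i-2$, and their second legs by $4i-1$ and $4i$. For a generator $x$ whose legs have numbers $p<p'$, put
\[
\phi_1(x)=p\hgt(\xi_1)+p'\hgt(\xi_2),\qquad\phi_2(x)=\hgt(\xi_2-\xi_1).
\]
In \eqref{eq3} and \eqref{eq4}, every $r_j^+$ acts on a leg of smaller number than $r_j^-$. So all terms other than the leading one have a strictly larger sum of $\phi_1$.

Now take two generators $\varphi,\psi$ in the same copy of $\Ee$, with $\phi_2(\varphi)\geq\phi_2(\psi)$. In both $J_1$ and $J_2$, the first copy of $R$ moves weight from a first leg to a second leg, which increases the sum of $\phi_1$. The second copy preserves this sum, increases $\phi_2(\varphi)$, and decreases $\phi_2(\psi)$ by the same amount. Thus $J_1$ and $J_2$ are triangular, with powers of $t$ on the diagonal, and so is $J_2^{-1}J_1$. This expresses $\varphi\psi$ as a power of $t$ times $\psi\varphi$, plus products $\psi'\varphi'$ which have either a larger sum of $\phi_1$, or the same sum of $\phi_1$ and a larger sum of $\phi_2^2$.

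Put $\omega=-c\,\phi_1-\phi_2^2$ with $c$ large. As there are finitely many relations, any two generators commute in $\gr\Ll$ up to a power of $t$, modulo products of two generators with the same total degree and a smaller sum of $\omega$. Order $\N^s$ first by $|a|$, then by $\sum\omega(x_i)a_i$, then lexicographically. There are finitely many words of each degree, so both claims follow by induction on the degree and the sum of $\omega$ of a word. The proof for $\Ee$ is contained in the above.
\end{proof}

\begin{lem}\label{lemFree}
Let $B$ be a Noetherian commutative $\A$-algebra.

\noindent 1. The rings $\Ll_B$ and $\Ee_B$ are left Noetherian.

\noindent 2. If $B$ is a domain and $Y=\Ll_By$ is a cyclic module, then $Y[1/f]$ is free over $B[1/f]$ for some non-zero $f\in B$.

\noindent 3. If $B$ is a field and $Y=\Ll_By$, there is a polynomial $p\in\Z[z]$ such that
\[
\sum_{m\geq0}\dim(\Ll_B^{\leq m}y)\,z^m=\frac{p(z)}{(1-z)\prod_i(1-z^{n_i})}.
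\]
\end{lem}

\begin{proof}
The order $\prec$ is a well-order. The graded ring for the filtration by the submodules $\sum_{b\preceq a}Bx^b$ is a quotient of a skew polynomial ring over $B$. This gives item 1.

Write $\sum_{b\preceq a}Bx^by\big/\sum_{b\prec a}Bx^by\cong B/\mathfrak a_a$. Proposition \ref{propPBW} gives $\mathfrak a_a\subset\mathfrak a_{a+b}$. By Dickson's lemma, the set $\{a:\mathfrak a_a\neq0\}$ is a finite union of translates $a^{(j)}+\N^s$. For item 2, take $f\neq0$ in all the $\mathfrak a_{a^{(j)}}$; after inverting $f$, each subquotient is zero or free of rank one. For item 3, the $x^ay$ with $\mathfrak a_a=0$ and $|a|\leq m$ form a basis of $\Ll_B^{\leq m}y$, and we count them by inclusion--exclusion.
\end{proof}

\section{Specializations at roots of unity}\label{secRoots}

In this section $g\geq2$. Put $C=\prod_in_i$, and fix an integer $N\geq1$ divisible by $6D$, by $N_0$, and by the numerator of $Ce$, where $N_0$ and $e$ are as in \S\ref{secX}. Let $\ell\nmid N$ be a prime and $\zeta\in\mathbb C$ a primitive $\ell$-th root of unity. We regard $\Lambda=\Z[\zeta,1/N]$ as an $\A$-algebra by $t\mapsto\zeta$. The letter $\kappa$ denotes a field which is a $\Lambda$-algebra.

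\subsection{The Frobenius center}
Lusztig's quantum Frobenius map \cite{Lu1}, \cite[Chap.~35]{Lu2} dualizes to a morphism of Hopf algebras $\Fr\colon\Lambda[G]\to\Oo_\Lambda$. It is injective over every $\kappa$, multiplies weights by $\ell$, and sends the highest matrix coefficient of weight $\lambda$ to that of weight $\ell\lambda$. Modulo $\zeta-1$ it is the map $f\mapsto f^\ell$ on $\mathbb F_\ell[G]$.

\begin{lem}\label{lemCenter}
The image of $\Fr$ is central in $\Oo_\Lambda$ and in $\Ee_\Lambda$. The map $\Fr^{\otimes2g}$ identifies $\Lambda[G^{2g}]$ with a central subalgebra $\Zz$ of $\Ll_\Lambda$, and $\Ll_\Lambda=\Oo_\Lambda^{\otimes2g}$ as a $\Zz$-module. Moreover $\mu\circ\Fr=\Fr^{\otimes2g}\circ\mu_{\rm cl}^*$.
\end{lem}

\begin{proof}
The $R$-matrix acts trivially when one of its two factors acts on the image of $\Fr$. Indeed, the weights of this image lie in $\ell P$, so $\Theta$ acts trivially. The terms of \eqref{eqR} with $n\geq\ell$ vanish, and those with $0<n<\ell$ act by zero because $n\beta\notin\ell P$. The first two claims now follow from \eqref{eq1}--\eqref{eq4}. For the same reason $v^2$ restricts to the counit on the image of $\Fr$. This image is a subcoalgebra, so \eqref{eqmu} restricts to the classical formula.
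\end{proof}

In particular, $\Mm_\Lambda$ is annihilated by the ideal $J\subset\Zz$ of $\Xx$. We give $\Zz$ the filtration of $\Lambda[G^{2g}]$.

\begin{lem}\label{lemFinite}
Let $B$ be a field $\kappa$ or the localization of $\Lambda$ at a maximal ideal. Then $\Zz_B^{\leq m}\subset\Ll_B^{\leq\ell m}$, and there are finitely many $e_j\in\Ll_B$ such that
\[
\Ll_B^{\leq m}\subset\textstyle\sum_j\Zz_B^{\leq m/\ell}\,e_j\qquad\text{for all }m .
\]
Moreover $\Ll_\kappa$ is a projective $\Zz_\kappa$-module.
\end{lem}

\begin{proof}
By Lemma \ref{lemCenter} it suffices to prove the analogous statements for $\Oo$. By (O2), a subbimodule of $\Oo_\kappa$ whose weights for $\rhd$ are all $\leq\ell\nu$ lies in $\Oo_{\leq\ell\nu}$. Therefore $\Fr(B[G]_{\leq\nu})\subset\Oo_{\leq\ell\nu}$; for local $B$, apply this to the fraction field. This proves the first inclusion.

Let $B=\kappa$, and let $\Rr^{\rm cl}=\gr\kappa[G]$, a Noetherian commutative ring. We claim that $\Rr$ is a finite $\Rr^{\rm cl}$-module via $\Fr$. Put $\sigma=(\ell-1)\rho$. We use the Andersen--Haboush identity, which holds over any such field \cite{AW}: the dual Weyl module $\nabla(\sigma+\ell\nu)$ is isomorphic to the tensor product of $\nabla(\sigma)$ with the Frobenius twist of the classical dual Weyl module of weight $\nu$. The multiplication
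\[
\Rr_\sigma\otimes\Rr_\nu^{\rm cl}\to\Rr_{\sigma+\ell\nu}
\]
is thus a non-zero morphism between isomorphic bimodules whose endomorphisms are scalars. So it is bijective. With (O3) we get $\Rr_{\lambda+\sigma+\ell\nu}=\Rr_{\lambda+\sigma}\star\Fr(\Rr_\nu^{\rm cl})$ for all $\lambda,\nu\in P_+$. Hence $\Rr'=\bigoplus_\lambda\Rr_{\lambda+\sigma}$ is finite over $\Rr^{\rm cl}$.

The subbimodule $\{x\in\Rr_\lambda:\Rr_\sigma\star x=0\}$ does not contain $c_\lambda$, so it is zero. Multiplication by the elements of a basis of $\Rr_\sigma$ therefore embeds the $\Rr^{\rm cl}$-module $\Rr$ in a finite direct sum of copies of $\Rr'$. This proves the claim.

Lifting homogeneous generators, we find $e_j\in\Oo_B^{\leq m_j}$ with
\[
\Oo_B^{\leq m}=\textstyle\sum_j\Fr\bigl(B[G]^{\leq(m-m_j)/\ell}\bigr)\star e_j\qquad\text{for all }m .
\]
If $B$ is local, we lift the $e_j$ from the residue field. The same equality then holds by Nakayama's lemma, applied to each finite $B$-module $\Oo_B^{\leq m}$.

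Finally, a Noetherian Hopf algebra over a field is flat over its central Hopf subalgebras \cite{Sc}. So the finite $\kappa[G]$-module $\Oo_\kappa$ is projective.
\end{proof}

\subsection{The rank of $\Mm$}
We call $\kappa$ \emph{admissible} if the $\Ee_\kappa$-module $\kappa$, defined by the counit, has projective dimension at most $d$. For example $\Lambda/(\zeta-1)=\mathbb F_\ell$ is admissible, because $\Ee_{\mathbb F_\ell}=\mathbb F_\ell[G]$ is regular of dimension $d$.

\begin{prop}\label{propRank}
If $\kappa$ is admissible, then $\Mm_\kappa$ is a finite torsion-free $\kappa[\Xx]$-module of rank $\ell^\delta$.
\end{prop}

\begin{proof}
Let $\mathsf P_\bullet\to\kappa$ be a resolution of length at most $d$ by finitely generated projective $\Ee_\kappa$-modules, and put $\mathsf C_\bullet=\Ll_\kappa\otimes_{\Ee_\kappa}\mathsf P_\bullet$. By Lemma \ref{lemFinite}, this is a complex of finite projective modules over the regular ring $\Zz_\kappa$, with $H_0=\Mm_\kappa$. If $f\in\kappa[G]$ vanishes at $1$, the central element $\Fr(f)$ acts by zero on $\kappa$, hence null-homotopically on $\mathsf P_\bullet$. By Lemma \ref{lemCenter} the homology of $\mathsf C_\bullet$ is thus annihilated by $J$, a prime ideal of height $d$.

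Suppose that the higher homology is non-zero, and localize at a minimal prime of its support. We get a complex of free modules of length at most $d$, over a local ring of depth at least $d$, whose higher homology is non-zero and of finite length. This contradicts the acyclicity lemma \cite{PeS}. Therefore
\begin{equation}\label{eqTor}
\Tor_1^{\Ee_\kappa}(\Ll_\kappa,\kappa)=0,
\end{equation}
and $\Mm_\kappa$ has projective dimension at most $d$ over $\Zz_\kappa$. By the Auslander--Buchsbaum formula, its associated primes have height at most $d$. As they contain $J$, they equal $J$. So $\Mm_\kappa$ is torsion-free over $\kappa[\Xx]$.

Next we show that its rank is that of $\Mm_{\mathbb Q(\zeta)}$. Let $\mathfrak p$ be the kernel of $\Lambda\to\kappa$. The rank and \eqref{eqTor} are insensitive to field extensions, so we may assume that $\mathfrak p\neq0$ and $\kappa=\Lambda/\mathfrak p$. Put $B=\Lambda_{\mathfrak p}$, with uniformizer $\pi$. Take a free resolution of $B$ over $\Ee_B$ and tensor it with $\Ll_B$. The long exact sequence for multiplication by $\pi$, together with \eqref{eqTor}, shows that $\Mm_B$ has no $\pi$-torsion. By \S\ref{secX}, the localization of $B[\Xx]$ at the prime ideal $(\pi)$ is a discrete valuation ring with uniformizer $\pi$. The corresponding localization of $\Mm_B$ is finite by Lemma \ref{lemFinite}, hence free. So $\Mm_\kappa$ and $\Mm_{\mathbb Q(\zeta)}$ have the same rank.

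It remains to compute the rank for one admissible field. For $\kappa=\mathbb F_\ell$, the module $\Mm_\kappa$ is $\mathbb F_\ell[\Xx]$, on which $f$ acts by multiplication by $f^\ell$. Its rank is $[\mathbb F_\ell(\Xx):\mathbb F_\ell(\Xx)^\ell]=\ell^\delta$.
\end{proof}

\subsection{Divisibility of ranks}

\begin{prop}\label{propDiv}
Let $Y=\Ll_\kappa y$ be a non-zero cyclic module which is annihilated by $J$ and torsion-free over $\kappa[\Xx]$. Then its rank $r$ is divisible by $\ell^\delta$.
\end{prop}

\begin{proof}
Embed $Y$ in $\kappa[\Xx]^r$, and choose $y_1,\dots,y_r\in Y$ linearly independent over $\kappa[\Xx]$. By Lemma \ref{lemFinite} there is a constant $c$ such that
\[
\bigoplus_{i=1}^r\kappa[\Xx]^{\leq(m-c)/\ell}\,y_i\ \subset\ \Ll_\kappa^{\leq m}y\ \subset\ \bigl(\kappa[\Xx]^{\leq m/\ell+c}\bigr)^r\qquad\text{for all }m .
\]
By \eqref{eqe} we get $\dim\Ll_\kappa^{\leq m}y\sim re\,(m/\ell)^\delta/\delta!$. With $p$ as in Lemma \ref{lemFree}, it follows that
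\[
\frac{re}{\ell^\delta}=\lim_{z\to1^-}\frac{(1-z)^\delta\,p(z)}{\prod_i(1-z^{n_i})}=\frac1C\,\lim_{z\to1^-}\frac{p(z)}{(1-z)^{s-\delta}} .
\]
The last limit is finite and $p\in\Z[z]$, so it is an integer. Thus $rCe/\ell^\delta\in\Z$. Since $\ell$ does not divide the numerator of $Ce$, the result follows.
\end{proof}

\begin{teo}\label{thmRoots}
If $\kappa$ is admissible, every non-zero endomorphism of the $\Ll_\kappa$-module $\Mm_\kappa$ is injective.
\end{teo}

\begin{proof}
By Propositions \ref{propRank} and \ref{propDiv}, every non-zero submodule of $\Mm_\kappa$ has rank at least $\ell^\delta$. The ranks of the kernel and the image of an endomorphism add up to $\ell^\delta$, so one of these two submodules is zero.
\end{proof}

\section{Closed surfaces of genus at least two}

\begin{lem}\label{lemAdm}
There is a finitely generated $\A$-subalgebra $B\subset k$ such that, for every morphism from $B$ to a field $\kappa$, the $\Ee_\kappa$-module $\kappa$ has projective dimension at most $d$.
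\end{lem}

\begin{proof}
The graded algebra of $U$ for the De Concini--Kac filtration is an iterated skew polynomial and skew Laurent ring in $d$ variables \cite[\S1.7]{DK}. So $U$ has global dimension at most $d$ \cite[\S7.5, \S7.6]{MR}. By \S\ref{secPhi}, a projective resolution of $k$ over $U$ is a flat resolution over $\Ee_k$. As $\Ee_k$ is left Noetherian, $k$ has projective dimension at most $d$ over $\Ee_k$.

By Lemma \ref{lemFree}, the $\Ee$-module $\A$ has a resolution $\mathsf P_\bullet$ by finitely generated free modules. Let $\Omega$ be its $d$-th syzygy. The exact sequence
\[
0\to\Omega\to\mathsf P_{d-1}\to\dots\to\mathsf P_0\to\A\to0
\]
consists of flat $\A$-modules, so it stays exact under every base change. The surjection $\mathsf P_d\to\Omega$ splits over $k$. Since $\Omega$ is finitely presented, it splits over some finitely generated $B\subset k$.
\end{proof}

\begin{teo}\label{thmHigher}
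Let $g\geq2$. Every non-zero endomorphism of the $\Ll_k$-module $\Mm_k$ is injective. In particular $\Ss_\g(\Sigma_g)$ is a domain.
\end{teo}

\begin{proof}
Suppose that $f\neq0$ is an endomorphism and that $f(y)=0$ with $y\neq0$. Let $\bar1$ be the generator of $\Mm$, so that $f(\bar1)\neq0$. Since $\Mm$ is finitely presented, $f$, $y$ and the relation $f(y)=0$ are defined over a finitely generated $\A$-subalgebra $B\subset k$. We take $B$ as in Lemma \ref{lemAdm}, and containing $1/N$ and $1/(t-1)$. After inverting finitely many further elements, Lemma \ref{lemFree} allows us to assume that $\Mm_B$ is free over $B$, and that $y$ and $f(\bar1)$ each have an invertible coordinate. Then $f$ specializes to a non-zero, non-injective endomorphism over every residue field of $B$.

In a finitely generated domain of characteristic zero, the equation $u+u'=1$ has finitely many solutions in units \cite{La}. The powers of $t$ are pairwise distinct units of $B$. So there is a prime $\ell\nmid N$ such that $1-t^\ell$ is not a unit. Let $\kappa$ be the quotient of $B$ by a maximal ideal containing $1-t^\ell$. As $t-1$ is invertible, $t$ has order $\ell$ in $\kappa$. Thus $\kappa$ is a $\Lambda$-algebra as in \S\ref{secRoots}, and it is admissible. This contradicts Theorem \ref{thmRoots}.

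The last claim follows from the embedding given after \eqref{eqSkein}.
\end{proof}

\begin{remark}\label{remRoots}{\rm
Apply Lemma \ref{lemAdm} to the field of rational functions $\mathbb Q(t)$. It shows that $\mathbb C$, with $t=e^{2i\pi/\ell}$, is admissible for all but finitely many primes $\ell$. For these $\ell$ and $g\geq2$, the algebra $\End_{\Ll_{\mathbb C}}(\Mm_{\mathbb C})$ is a domain by Theorem \ref{thmRoots}. Proposition \ref{propDiv} needs $\ell$ to be prime to $N$, so the method does not reach all roots of unity.}
\end{remark}

\section{The torus}

The morphism $\Psi$ constructed below is defined over $k$, and all claims about it can be checked after extending scalars. So we assume that $k$ is algebraically closed.

\subsection{The skein category of the annulus}
For $V,V'\in\mathcal C$, let $\Pp(V,V')$ be the space of elements of $\Phi(\Ee_k)\otimes\Hom_k(V,V')$ which commute with the diagonal action of $U$. Each $f\in\Pp(V,V')$ gives morphisms $f_M\colon M\otimes V\to M\otimes V'$, natural in the $U$-module $M$.

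The category $\Pp$ is the skein category of the annulus: a ribbon graph is evaluated by threading a strand colored by $M$ through the hole. Moreover $\Sigma_1\times[0,1]$ is the product of an annulus and a circle, so its skein module is the cocenter of $\Pp$:
\[
\Ss:=\Ss_\g(\Sigma_1)=\Bigl(\bigoplus_V\Pp(V,V)\Bigr)\Big/\langle ff'-f'f\rangle .
\]
See \cite{BBJ1,Co,GJS} for these descriptions. The product of $\Ss$ is induced by nesting annuli. For $f\in\Pp(V,V)$ and $f'\in\Pp(V',V')$ it is represented by the element $f\odot f'\in\Pp(V\otimes V',V\otimes V')$ with
\[
(f\odot f')_M=f'_{M\otimes V}\circ(f_M\otimes\mathrm{id}).
\]

Let $M(\tau)$ be the Verma module whose highest weight vector $m_\tau$ has weight $\tau\in\Hom(P,k^\times)$. For $\nu\in P$ let $q^\nu$ be the character $\xi\mapsto q^{(\nu,\xi)}$. We view $\sY^\xi$ as the function $\tau\mapsto(\tau q^\rho)(2\xi)$, and write $k[\sY]$ for the span of these functions.

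The algebra $Z=\Pp(k,k)$ is central in $U$. It has a basis formed by the images $z_\lambda$ of the quantum traces of the $V_\lambda$, and by \eqref{eqPhi} the element $z_\lambda$ acts on $M(\tau)$ by $\ch_{V_\lambda}(\sY)(\tau)$. We identify $Z$ with $k[\sY]^W$. The category $\Pp$ is $Z$-linear, and the resulting $Z$-module structure on $\Ss$ is left multiplication. Let $k_\tau$ be the $Z$-module given by the central character of $M(\tau)$. Two weights $\tau,\tau'$ are \emph{linked} if they give the same central character, that is, if $(\tau q^\rho)^2$ and $(\tau'q^\rho)^2$ are $W$-conjugate.

\subsection{Verma modules}
We work in the category O of finitely generated modules with weights in $\tau q^P$ on which the $E_i$ act locally nilpotently. We use the following standard facts. The module $M(\tau)\otimes V$ has a Verma flag in which $M(\tau q^\nu)$ occurs $\dim V[\nu]$ times. A non-zero morphism $M(\tau q^{\nu'})\to M(\tau q^\nu)$ is injective. If such a morphism exists, or if $\mathrm{Ext}^1(M(\tau q^{\nu'}),M(\tau q^\nu))\neq0$, then the two weights are linked and $\nu'\leq\nu$. By the Shapovalov determinant formula \cite[\S1.9]{DK}, $M(\tau)$ is reducible if and only if $\tau$ lies on one of the \emph{walls}
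\[
\sY^\alpha=q^{n(\alpha,\alpha)}\qquad(\alpha\text{ a positive root},\ n\geq1).
\]

Call $\tau$ \emph{maximal} if it is not linked to any $\tau q^\nu$ with $\nu\in Q_+\setminus\{0\}$. Then $\Hom(M(\tau),-)$ is the functor which takes the $\tau$-weight space of the summand with the generalized central character of $\tau$. So $M(\tau)$ and all the $M(\tau)\otimes V$ are projective. Moreover $\Hom(M(\tau),M(\tau q^\nu))=0$ for $\nu\neq0$. Using Verma flags and duality we get, for maximal $\tau$,
\begin{equation}\label{eqDim}
\begin{aligned}
\dim\Hom\bigl(M(\tau),M(\tau q^{\nu})\otimes V\bigr)&=\dim V[-\nu],\\
\dim\Hom\bigl(M(\tau)\otimes V,M(\tau q^\nu)\bigr)&=\dim V[\nu].
\end{aligned}
\end{equation}

For transcendental $q$ the next proposition is contained in the work of Joseph and Letzter \cite{JL}. We check that it holds for our $t$, using their determinant method and Baumann's approach to the separation of variables \cite{Ba}.

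\begin{prop}\label{propJL}
The $Z$-module $\Pp(V,V')$ is finitely generated. If $\tau$ is maximal, then
\[
\Pp(V,V')\otimes_Zk_\tau\longrightarrow\Hom_U\bigl(M(\tau)\otimes V,M(\tau)\otimes V'\bigr)
\]
is bijective.
\end{prop}

\begin{proof}
By duality it suffices to treat $\Pp(k,V)$. Put $m=\dim V[0]$. In view of \eqref{eqDim}, it is enough to find $m$ generators of this $Z$-module which act by linearly independent maps on every Verma module.

\emph{Generators.} By the Peter--Weyl theorem, $\Pp(k,V)=\bigoplus_\lambda\Pp_\lambda$ with $\Pp_\lambda\cong\Hom_U(V_\lambda\otimes V_\lambda^*,V)$. For $h\in\Pp(k,V)$, let $\hc(h)(\tau)\in V[0]$ be the coefficient of $m_\tau$ in $h(m_\tau)$. The map $\hc$ is $Z$-linear. If $h\in\Pp_\lambda$, then by \eqref{eqPhi} $\hc(h)$ is a combination of the $\sY^\xi$, where $\xi$ runs over the weights of $V_\lambda$. Up to a non-zero scalar, the coefficient of $\sY^\lambda$ is the value of $h$ on the tensor product of a highest and a lowest weight vector. By \cite[\S23.3]{Lu2}, this coefficient identifies $\Pp_\lambda$ with
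\[
V[0]^\lambda=\bigl\{w\in V[0]:E_i^{\langle\lambda,\alpha_i^\vee\rangle+1}w=0\text{ for all }i\bigr\}.
\]
The dual canonical basis is compatible with the kernels of the powers of all the $E_i$ \cite{Ka}. So there are a basis $(w_b)$ of $V[0]$ and weights $\lambda_b\in P_+$ such that $V[0]^\lambda$ is spanned by the $w_b$ with $\lambda-\lambda_b\in P_+$. Let $h_b\in\Pp_{\lambda_b}$ correspond to $w_b$. Every element of $\Pp_\lambda$ is congruent to a combination of the $z_{\lambda-\lambda_b}h_b$ modulo $\bigoplus_{\lambda'<\lambda}\Pp_{\lambda'}$. By induction the $h_b$ generate.

\emph{The determinant.} Let $\mathsf D=\det(\hc(h_b))_b\in k[\sY]$ and $\eta=\sum_b\lambda_b$. The coefficient of $\sY^\eta$ in $\mathsf D$ is non-zero, and all exponents $\xi$ of $\mathsf D$ satisfy $w_0\eta\leq\xi\leq\eta$. For a root $\alpha$ put $m_\alpha=\sum_{n\geq1}\dim V[n\alpha]$. Then $\langle\eta,\alpha_i^\vee\rangle$ is the sum of the ranks of the $E_i^n$ on $V[0]$, $n\geq1$, which is $m_{\alpha_i}$. As $m_\alpha$ is $W$-invariant, we obtain $2\eta=\sum_{\alpha>0}m_\alpha\alpha$ and $w_0\eta=-\eta$. We claim that $\mathsf D$ is divisible by
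\[
\Pi=\prod_{\alpha>0}\ \prod_{n\geq1}\bigl(\sY^\alpha-q^{n(\alpha,\alpha)}\bigr)^{\dim V[n\alpha]}.
\]
Let $\tau$ be a generic point of a component of the wall $(\alpha,n)$, over an algebraically closed extension of $k$. If $w(\tau q^\rho)^2=(\tau q^{\rho+\nu})^2$, then $w$ fixes pointwise the identity component of $\ker\alpha$. So $w=1$ or $w=s_\alpha$, which gives $\nu=0$ or $\nu=-n\alpha$. Hence $\tau$ is maximal, and the reducible module $M(\tau)$ contains $M(\tau q^{-n\alpha})$. By \eqref{eqDim}, the $m$-dimensional space $\Hom(M(\tau),M(\tau)\otimes V)$ has a subspace of dimension $\dim V[n\alpha]$ on which the coefficient of $m_\tau$ vanishes. So the matrix $(\hc(h_b)(\tau))_b$ has corank at least $\dim V[n\alpha]$. Distinct walls have no common component, and the claim follows.

The exponents of $\Pi$ range from $0$ to $2\eta$, and those of $\mathsf D$ lie between $-\eta$ and $\eta$. Comparing widths along a generic linear form which is positive on the positive roots, we see that $\mathsf D/\Pi$ is a non-zero monomial. Thus the $h_b$ are linearly independent on every simple Verma module. Every Verma module contains a simple one, since only finitely many weights $\tau q^\nu$ are linked to $\tau$. This completes the proof.
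\end{proof}

Let $\|\cdot\|$ be the Euclidean norm on $P$. For $r\geq0$, let $\Ss_r\subset\Ss$ be the span of the classes of the $\Pp(V_\lambda,V_\lambda)$ with $\|\lambda\|\leq r$, and put $n_r=\#\{\nu\in P:\|\nu\|\leq r\}$. The $\Ss_r$ are finite $Z$-modules, and they exhaust $\Ss$ because $\mathcal C$ is semisimple. The following bound is the key point.

\begin{prop}\label{propFiber}
For every maximal ideal $\mathfrak m$ of $Z$ we have $\dim\Ss_r/\mathfrak m\Ss_r\leq n_r$.
\end{prop}

\begin{proof}
Since $q$ has infinite order, there is a group morphism $\mathrm{re}\colon k^\times\to\mathbb Q$ with $\mathrm{re}(q)=1$. To a weight $\tau$ associate $x\in P\otimes\mathbb Q$ by $(x,\xi)=\mathrm{re}((\tau q^\rho)(\xi))$. Choose $\tau$ with $k_\tau=Z/\mathfrak m$ such that $x$ is dominant. If $\tau q^\nu$ and $\tau q^{\nu'}$ are linked, then $\|x+\nu\|=\|x+\nu'\|$, that is, $\|\nu'\|^2-\|\nu\|^2=2(x,\nu-\nu')$. Hence
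\begin{equation}\label{eqNorm}
\tau q^\nu,\ \tau q^{\nu'}\text{ linked and }\nu'\leq\nu\quad\Longrightarrow\quad\|\nu'\|\geq\|\nu\| .
\end{equation}
Taking $\nu'=0$ shows that $\tau$ is maximal. Write $M_\nu=M(\tau q^\nu)$ and $T_V=M(\tau)\otimes V$.

Fix $\lambda\in P_+$ and put $T=T_{V_\lambda}$. Call $V$ \emph{small} if all its weights have norm $<\|\lambda\|$. Call a morphism \emph{small} if it factors through $T_V$ for some small $V$. Small morphisms between two given modules form a subspace.

\emph{Step 1: if $\|\nu\|<\|\lambda\|$, every morphism $T\to M_\nu$ is small.} Let $V$ be the simple module having $\nu$ as an extremal weight; it is small. By \eqref{eqDim} there is a non-zero morphism $\phi\colon T_V\to M_\nu$. Consider the first step of a Verma flag of $T_V$ on which $\phi$ does not vanish. It yields an embedding $M_{\nu'}\hookrightarrow\mathrm{im}(\phi)\subset M_\nu$, where $\nu'$ is a weight of $V$. By \eqref{eqNorm} we have $\|\nu'\|\geq\|\nu\|$, so $\nu'\in W\nu$. By \eqref{eqDim}, the spaces $\Hom(T,M_{\nu'})\subset\Hom(T,M_\nu)$ then have the same dimension. So every morphism $T\to M_\nu$ takes values in $\mathrm{im}(\phi)$. It lifts through $\phi$ because $T$ is projective.

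\emph{Step 2: the small endomorphisms have codimension at most $|W\lambda|$ in $\End(T)$.} By \eqref{eqNorm}, $\mathrm{Ext}^1(M_{\nu'},M_\nu)=0$ when $\|\nu'\|<\|\nu\|$. So we can reorder a Verma flag of $T$ to obtain a submodule $T'$, filtered by modules $M_\nu$ with $\|\nu\|<\|\lambda\|$, such that $T/T'$ is filtered by the $M_\nu$, $\nu\in W\lambda$, each occurring once. By \eqref{eqDim} we have $\dim\Hom(T,T/T')=|W\lambda|$.

It remains to see that every morphism $T\to T'$ is small. We argue by induction on the length of the flag of $T'$. By Step 1, the composite with the projection onto the top quotient $M_\nu$ factors through a morphism $T_V\to M_\nu$ with $V$ small. We lift this morphism to $T'$, using that $T_V$ is projective. After subtracting the resulting small morphism, we are left with a morphism into the previous step of the flag.

\emph{Conclusion.} By Proposition \ref{propJL}, $\Pp(V_\lambda,V_\lambda)\otimes_Zk_\tau=\End(T)$, and a small endomorphism comes from a composite $f'f$ in $\Pp$ through a small $V$. Its class in $\Ss$ is that of $ff'$, which lies in the span of the classes of the $\Pp(V_{\lambda'},V_{\lambda'})$ with $\|\lambda'\|<\|\lambda\|$. So each $\lambda$ with $\|\lambda\|\leq r$ contributes at most $|W\lambda|$ to the dimension of $\Ss_r/\mathfrak m\Ss_r$. These numbers add up to $n_r$.
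\end{proof}

\subsection{The morphism to the quantum torus}
For a module $Y$ put $H(Y)=Y/\sum_iF_iY$. The map $w\mapsto m_\tau\otimes w$ identifies $V[\nu]$ with the $\tau q^\nu$-weight space of $H(M(\tau)\otimes V)$. For $f\in\Pp(V,V)$, let $\Psi_\nu(f)(\tau)$ be the trace of $f$ on this weight space.

In $H(M(\tau)\otimes V)$ we have $F_iK_im\otimes K_iw=-m\otimes F_iK_iw$. Since $\Phi(\Ee_k)\subset U'$, it follows that $\Psi_\nu(f)\in k[\sY]$. Define
\[
\Psi(f)=\sum_\nu\Psi_\nu(f)\,\sX^\nu\in\T .
\]

\begin{lem}\label{lemPsi}
$\Psi$ induces a morphism of algebras $\Ss\to\T^W$, with $\Psi(\mathrm{id}_V)=\ch_V(\sX)$ and $\Psi(z_\lambda)=\ch_{V_\lambda}(\sY)$.
\end{lem}

\begin{proof}
As $H$ is a functor, $\Psi(ff')=\Psi(f'f)$, so $\Psi$ descends to $\Ss$. The two values are clear.

List the weights $\nu_1,\nu_2,\dots$ of $V$, with higher weights first. Let $Y_j\subset M(\tau)\otimes V$ be the submodule generated by the weight spaces of weights $\tau q^{\nu_1},\dots,\tau q^{\nu_j}$. It is stable under $f$. The quotient $Y_j/Y_{j-1}$ is $M(\tau q^{\nu_j})$ tensored with the multiplicity space $V[\nu_j]$, and $f$ acts on the multiplicity space with trace $\Psi_{\nu_j}(f)(\tau)$. By naturality, $f\odot f'$ preserves the flag $Y_j\otimes V'$. The functor $H$ is exact on modules with a Verma flag, so
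\[
\Psi_\xi(f\odot f')(\tau)=\sum_\nu\Psi_\nu(f)(\tau)\,\Psi_{\xi-\nu}(f')(\tau q^\nu).
\]
This says that $\Psi$ is multiplicative.

Let $\lambda\in P_+$ be such that all the $\lambda+\nu_j$ are dominant, and let $s_i\cdot\lambda=s_i(\lambda+\rho)-\rho$. The decompositions by central characters of $M(q^\lambda)\otimes V$ and of its $f$-stable submodule $M(q^{s_i\cdot\lambda})\otimes V$ are
\[
\bigoplus_\nu M(q^{\lambda+\nu})\otimes V[\nu]\ \supset\ \bigoplus_\nu M(q^{s_i\cdot(\lambda+\nu)})\otimes V[s_i\nu].
\]
The weight $q^{s_i\cdot(\lambda+\nu)}$ has multiplicity one in $M(q^{\lambda+\nu})$. So the inclusion induces an injection, hence a bijection, $V[s_i\nu]\to V[\nu]$ which commutes with $f$. Thus $\Psi_{s_i\nu}(f)(q^{s_i\cdot\lambda})=\Psi_\nu(f)(q^\lambda)$. These points $q^\lambda$ are Zariski dense, so $\Psi(f)$ is $W$-invariant.
\end{proof}

Let $\theta^\lambda$ be the automorphism of $k[\sY]$ defined by $\sX^\lambda p=\theta^\lambda(p)\sX^\lambda$. For $\lambda\in P_+$ with stabilizer $W_\lambda$, and $p\in k[\sY]^{W_\lambda}$, let $[p,\lambda]\in\T^W$ be the sum of the $w(p\sX^\lambda)$ over $w\in W/W_\lambda$. Every element of $\T^W$ is uniquely a sum of such terms, one for each $\lambda$. The sums with $\|\lambda\|\leq r$ form a left $Z$-module $\T^W_r$ of rank $n_r$.

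Let $\Bb\subset\T^W$ be the subalgebra generated by $Z$ and the $\ch_V(\sX)$. Let $\Bb_r\subset\T^W_r$ be the span of the $z\ch_{V_\lambda}(\sX)z'$ with $z,z'\in Z$ and $\|\lambda\|\leq r$.

\begin{lem}\label{lemGen}
1. The left $Z$-module $\Bb_r$ has rank $n_r$.

\noindent 2. The algebra $\T^W$ is simple, and $\Bb=\T^W$.
\end{lem}

\begin{proof}
1. We have $z\ch_{V_\lambda}(\sX)z'=[z\,\theta^\lambda(z'),\lambda]$ modulo terms of smaller norm. So it suffices to show that the algebra generated by $Z$ and $\theta^\lambda(Z)$ has rank $|W\lambda|$ over $Z$. By Galois theory this amounts to showing that an element $w\in W$ which fixes $\theta^\lambda(Z)$ pointwise lies in $W_\lambda$. For such a $w$, the automorphism $\theta^{w\lambda-\lambda}$ fixes $Z$ pointwise, so it has finite order. As $q$ is not a root of unity, $w\lambda=\lambda$.

2. We follow the argument of \cite{LS1} for Weyl algebras. The algebra $\T$ is simple because $q$ is not a root of unity. Its units are scalar multiples of monomials, so $W$ acts by outer automorphisms. Hence $\T^W$ is simple \cite[Chap.~2]{Mo}.

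We claim that $\T^W$ is a finite right $\Bb$-module. For a set $A$ of simple roots, let $\lambda_A$ be the sum of the corresponding fundamental weights. Choose finitely many generators $p_{A,j}$ of $k[\sY]^{W_{\lambda_A}}$ as a module over $\theta^{\lambda_A}(Z)$. If $z\in Z$ and $\nu\in P_+$ is supported on $A$, then
\[
[p_{A,j},\lambda_A]\;z\,\ch_{V_\nu}(\sX)=[p_{A,j}\,\theta^{\lambda_A}(z),\lambda_A+\nu]
\]
modulo terms of smaller norm. Every dominant weight is of the form $\lambda_A+\nu$, so the $[p_{A,j},\lambda_A]$ generate by induction on the norm.

By item 1, $\T^W/\Bb$ is a torsion left $Z$-module. So some non-zero $z\in Z$ multiplies all these generators into $\Bb$ from the left, whence $z\T^W\subset\Bb$. The anti-automorphism $\sX^\nu\mapsto\sX^{-\nu}$, $\sY^\xi\mapsto\sY^\xi$ of $\T$ preserves $\T^W$ and $\Bb$, so also $\T^Wz\subset\Bb$. Thus $\Bb$ contains the non-zero ideal $\T^Wz^2\T^W$, which is $\T^W$.
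\end{proof}

\begin{teo}\label{thmTorus}
The morphism $\Psi\colon\Ss_\g(\Sigma_1)\to\T^W$ is an isomorphism. In particular $\Ss_\g(\Sigma_1)$ is a simple domain, generated by the colorings of the two standard loops.
\end{teo}

\begin{proof}
The classes of $\mathrm{id}_{V_\lambda}$ and of $z_\lambda$ are the two standard loops, suitably oriented and colored by $V_\lambda$. By Lemmas \ref{lemPsi} and \ref{lemGen}, their images generate $\T^W$. So $\Psi$ is surjective.

The submodule $\Ss_r$ is stable under multiplication by $Z$ on both sides. Hence $\Bb_r\subset\Psi(\Ss_r)$, and $\Psi(\Ss_r)$ has rank at least $n_r$. By Proposition \ref{propFiber} and Nakayama's lemma, the finite $Z$-module $\Ss_r$ is locally generated by $n_r$ elements. Since $Z$ is a domain, $\Ss_r$ is locally free of rank $n_r$. The kernel of $\Psi$ on $\Ss_r$ is then a torsion-free module of rank zero, so it vanishes. As the $\Ss_r$ exhaust $\Ss$, the morphism $\Psi$ is injective.
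\end{proof}

\end{document}
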